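\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\bG}{\mathbf{G}}\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\hD}{\widehat{D}}\newcommand{\hJ}{\widehat{\mathcal{J}}}
\newcommand{\tN}{\widetilde{N}}
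\newcommand{\Ga}{\Gamma}\newcommand{\eps}{\varepsilon}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\bl}{bl}\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\DL}{DL}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\N}{N}\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hpo}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

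\title[Galois refinements of the Alperin--McKay conjecture]{Deligne--Lusztig varieties and the Galois\\ refinements of the Alperin--McKay conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Isaacs, Navarro and Turull refined the McKay and Alperin--McKay conjectures to include degree congruences, Galois action and local Schur indices. For a quasi-simple group of Lie type and an odd non-defining prime $\ell$, we construct a bimodule over $\QQ_\ell$ that matches the characters of $\ell'$-degree with those of a local subgroup. It respects all three refinements, and does so in every finite group containing the given one as a normal subgroup. This proves the inductive McKay--Navarro condition for these groups, with three families of exceptions at $\ell=3$. At good primes not dividing the order of the centre we treat the height zero characters of all blocks.
\end{abstract}

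\maketitle

\section{Introduction}

The McKay conjecture states that a finite group and the normaliser of one of its Sylow $\ell$-subgroups have equally many irreducible characters of degree prime to $\ell$. Alperin extended it to the height zero characters of a block. Much more than an equality of numbers is expected. Isaacs and Navarro \cite{IN02} predicted congruences between the degrees, Navarro \cite{Na04} predicted compatibility with the Galois group of $\QQ_\ell$, and Turull \cite{Tu08} asked for one bijection which has both properties and also preserves Schur indices over $\QQ_\ell$.

Cabanes and Sp\"ath \cite{CS} proved the McKay conjecture, using the reduction to simple groups by Isaacs, Malle and Navarro \cite{IMN07}. Navarro's refinement was reduced to the \emph{inductive McKay--Navarro condition} by Navarro, Sp\"ath and Vallejo \cite{NSV20}, and a reduction of the blockwise version was recently given by Chen \cite{Ch26}. The inductive McKay--Navarro condition has been established in defining characteristic by work of Ruhstorfer \cite{Ru21}, for the Suzuki and Ree groups by Johansson \cite{Jo}, and at the prime $2$ by Ruhstorfer and Schaeffer Fry \cite{RS25}.

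The main remaining case is that of groups of Lie type at odd non-defining primes. The difficulty is that one has to control Galois automorphisms, group automorphisms and Clifford theory simultaneously. For the Alperin weight conjecture, Feng, Li and Zhang \cite{FLZ22} handled the last two by realising their bijections through the bimodules of Bonnaf\'e--Rouquier and Bonnaf\'e--Dat--Rouquier \cite{BR03,BDR17}. Those bimodules compare a group with a Levi subgroup. In this paper we construct a bimodule which compares the group directly with a local subgroup.

Characters take values in $\Qb$. Let $N\le\Ga$ be finite groups. We call an injection $\psi\mapsto\chi$ from a Galois stable subset of $\Irr(N)$ to $\Irr(\Ga)$ a \emph{Turull map} if the following hold.
\begin{enumerate}[(T1)]
\item It commutes with $\Gal(\Qb/\QQ_\ell)$ and preserves Schur indices over $\QQ_\ell$.
\item The quotient of $|\Ga|/\chi(1)$ by $|N|/\psi(1)$ lies in $\pm1+\ell\ZZ_\ell$.
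\item The blocks satisfy $\bl(\psi)^\Ga=\bl(\chi)$.
\end{enumerate}

Let $\bG$ be a simple algebraic group of simply connected type over $\F_q$, with Frobenius endomorphism $F$, and assume that $G=\bG^F$ is quasi-simple. Let $\ell\nmid q$ be an odd prime dividing $|G|$, and let $d$ be the order of $q$ modulo $\ell$.

\begin{mainthm}\label{main1}
Let $\Ga$ be a finite group with $G\unlhd\Ga$, and let $N$ be the stabiliser in $\Ga$ of a Sylow $d$-torus of $\bG$. There is a Turull map from the characters of $N$ lying over $\Irr_{\ell'}(N\cap G)$ onto the characters of $\Ga$ lying over $\Irr_{\ell'}(G)$.

If $G$ is the universal covering group of $G/Z(G)$, then $G/Z(G)$ satisfies the inductive McKay--Navarro condition at $\ell$, except possibly when $\ell=3$ and $G$ is $\SL_3(q)$ with $q\equiv4,7$, or $\SU_3(q)$ with $q\equiv2,5$, or $\mathsf G_2(q)$ with $q\equiv2,4,5,7\pmod 9$.
\end{mainthm}

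For an $\ell$-subgroup $D$ of a finite group $H$, let $\Irr_0(H\mid D)$ be the set of height zero characters in the blocks with defect group $D$.

\begin{mainthm}\label{main2}
Assume that $\ell$ is good for $\bG$, that $\ell\nmid|Z(G)|$, and that $\ell\ne3$ if $G={}^3\mathsf D_4(q)$. Let $D\neq1$ be a defect group of an $\ell$-block of $G$. Then $D$ has a unique maximal normal elementary abelian subgroup $A$. Let $\Ga$ be a finite group with $G\unlhd\Ga=G\N_\Ga(D)$, and put $N=\N_\Ga(A)$. There is a Turull map from the characters of $N$ lying over $\Irr_0(N\cap G\mid D)$ onto the characters of $\Ga$ lying over $\Irr_0(G\mid D)$.
\end{mainthm}

Both maps come from a $\Ga/G$-graded Morita equivalence over $\QQ_\ell$; see Theorem \ref{thm:bimodule}. The construction uses neither the Jordan decomposition of characters nor any knowledge of the action of automorphisms on $\Irr(G)$.

The bimodule is the cohomology of a Deligne--Lusztig variety of the kind proposed by Brou\'e, Malle and Michel \cite{BMM93,BM97} for blocks with abelian defect groups. The normaliser does not act on this variety, but a braid group does \cite{BM97,DM14}. We show that the pure braids act trivially modulo $\ell$ in a suitable order. We then twist the action by the powers of a Galois automorphism of the braid group. The twists interpolate to an analytic family over the $\ell$-adic unit disc, and at the centre of the disc the action factors through the normaliser. The use of Galois weights in this way is due to Litt \cite{Lit18}; compare also Poonen \cite{Po14}.

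We also need the disjointness of the cohomology groups of these varieties. For varieties attached to roots of the full twist this is the subject of recent work of Eteve \cite{Et26}. We require it for parabolic varieties and all Lusztig series, so we include a proof, without claiming priority.

Our results do not prove the conjectures for all finite groups. Besides the exceptions listed above, we do not treat the prime $2$, exceptional covering groups, or simple groups not of Lie type. At the primes excluded in Theorem \ref{main2} we treat only blocks of maximal defect.

\vspace{1ex}

Notation is fixed in Section \ref{sec:pre}. Section \ref{sec:sod} contains a general result on semiorthogonal decompositions, which yields disjointness in Section \ref{sec:disj}. Only Corollary \ref{cor:disj} is used afterwards. The bimodule is constructed in Section \ref{sec:action}, and the two main theorems are deduced in Section \ref{sec:proofs}.

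\section{Preliminaries}\label{sec:pre}

\subsection{General notation}
For blocks we follow \cite{Lin18}. We write $\cO$ for the ring of integers of a sufficiently large finite extension of $\QQ_\ell$. If $Q$ is an $\ell$-subgroup of a finite group $H$, then $\br_Q(x)$ is the part of $x\in\cO H$ supported on $\C_H(Q)$. Modulo $\ell$, this is a ring homomorphism on $(\cO H)^Q$.

Let $i,j\in(\cO H)^Q$ be idempotents whose images under $\br_Q$ agree over the residue field. They have the same multiplicities at all local points of $Q$. Hence
\begin{equation}\label{eq:idem}
\chi(i)\equiv\chi(j)\pmod\ell\qquad\text{for all }\chi\in\Irr(H).
\end{equation}

\subsection{Deligne--Lusztig varieties}
Let $\bG$ be connected reductive over $\F_q$, where $q$ is a power of $p\ne\ell$. On the cocharacter lattice $X_*(\bT)$ of an $F$-stable torus, $F$ acts as $q\phi$ with $\phi$ of finite order. A real cocharacter $a$ determines a parabolic subgroup $\bP(a)$, whose unipotent radical has the roots $\alpha$ with $\alpha(a)>0$. Fix $d\ge1$ and write
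$$\zeta=e^{2\pi i/d}=e^{i\tau},\qquad 0\le\tau\le\pi.$$

\begin{defn}
A \emph{$\zeta$-pair} $(\bL,\bP)$ of $\bG$ consists of an $F$-stable Levi subgroup $\bL$ and a parabolic subgroup $\bP=\bP(\re v)$. Here $v\in X_*(Z^\circ(\bL))\otimes\CC$ satisfies $\phi v=\zeta v$, and $\re\alpha(v)\neq0$ for all roots $\alpha$ outside $\bL$.
\end{defn}

The Levi subgroups which occur are the $d$-split ones, and $F(\bP)=\bP(\re\zeta v)$. Let $\bU$ be the unipotent radical of $\bP$, and put
$$\bY_\bU=\{g\bU\mid g^{-1}F(g)\in\bU\cdot F(\bU)\},\qquad C^\bG_\bU=\RG_c(\bY_\bU,\Qb)[\dim\bY_\bU].$$
We write $\cR^\bG_\bL=C^\bG_\bU\otimes_{\bL^F}-$, and ${}^*\cR^\bG_\bL$ for its two-sided adjoint. Up to sign, these functors induce Lusztig induction $R^\bG_\bL$ and restriction ${}^*R^\bG_\bL$. They are transitive: a $\zeta$-pair of $\bL$ with vector $v'$ gives the $\zeta$-pair of $\bG$ with vector $v+\epsilon v'$, for small $\epsilon>0$. We call $\mu\in\Irr(\bL^F)$ \emph{$\zeta$-cuspidal} if ${}^*R^\bL_\bM\mu=0$ for all $\zeta$-pairs of $\bL$ with Levi subgroup $\bM\ne\bL$.

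\subsection{Mutations}\label{subsec:mut}
Let $\cC$ be a triangulated category with a given set of exact endofunctors, called \emph{operators}. All subcategories are strictly full, triangulated and stable under the operators. A functor between subcategories is \emph{linear} if it commutes with each operator up to isomorphism of objects.

A \emph{decomposition} is a sequence $(\cA_1,\dots,\cA_n)$ of subcategories which generate $\cC$ and satisfy $\Hom(\cA_i,\cA_j)=0$ for $i<j$. Every object then has a unique filtration with $i$-th piece in $\cA_i$. The resulting projections $\cC\to\cA_i$ are linear.

A subcategory is \emph{admissible} if it belongs to a doubly infinite sequence of subcategories in which any two consecutive terms form a decomposition. Equivalently, its inclusion has all iterated adjoints and these are linear. Hence, if $\cA\subseteq\cB$ with $\cB$ admissible in $\cC$, then $\cA$ is admissible in $\cB$ if and only if it is admissible in $\cC$. A decomposition is admissible if the subcategories generated by its initial segments are.

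In an admissible decomposition, consecutive terms $(\cA,\cB)$ can be replaced by a unique pair $(\cB,\cA')$, or $(\cB',\cA)$, generating the same subcategory. The result is admissible, and projection gives a linear equivalence $\cA\to\cA'$, or $\cB\to\cB'$. These \emph{mutations} satisfy the braid relations \cite{BK90}.

We use this in the topological form familiar from Picard--Lefschetz theory. Let $\Xi$ be a finite set. There is a covering of the space of injections $z:\Xi\to\CC$ whose fibre, when the real parts are distinct, is the set of admissible decompositions indexed by $\Xi$ in order of increasing real part. When two real parts cross, the component of the point with smaller imaginary part is mutated. Components are transported along paths by linear equivalences, which up to isomorphism depend only on the homotopy class of the path.

Suppose that a cluster of points, with consecutive components $\cA_1,\dots,\cA_r$, turns counterclockwise. The definitions give the following.
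\begin{enumerate}[(M1)]
\item After a half turn, the new components $\cA'_r,\dots,\cA'_1$ are characterised by $\langle\cA'_r,\dots,\cA'_i\rangle=\langle\cA_i,\dots,\cA_r\rangle$ for all $i$. The transport $\cA_i\to\cA_i'$ is the projection.
\item A full turn replaces each initial segment by its double right orthogonal in $\langle\cA_1,\dots,\cA_r\rangle$. So if it fixes the decomposition, then the $\cA_i$ are mutually orthogonal. In that case every motion within the cluster acts trivially.
\end{enumerate}

\section{Invariant semiorthogonal decompositions}\label{sec:sod}

Let $\Xi$ be a finite set of real functions $f(\theta,\theta')$ on $\RR^2$, each bilinear in $(\cos\theta,\sin\theta)$ and $(\cos\theta',\sin\theta')$. Fix a locally finite set of horizontal and vertical lines, stable under $\pi\ZZ^2$, and call them \emph{walls}. Suppose that for each point $x$ off the walls we have subcategories $\cA_f(x)$ of $\cC$, locally constant in $x$, with the following properties.
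\begin{enumerate}[(D1)]
\item They generate $\cC$, and $\Hom(\cA_f(x),\cA_g(x))=0$ if $f\ne g$ and $f(x)\le g(x)$.
\item Let $x'=x+(h,0)$ or $x'=x+(0,h)$, with $0<h\le\pi$. Then $\cA_f(x)$ lies in the subcategory generated by $\cA_f(x')$ and by those $\cA_g(x')$ with $g(x)>f(x)$ and $g(x')<f(x')$. The projection $\cA_f(x)\to\cA_f(x')$ is an equivalence.
\end{enumerate}
Put $y=(\tau,-\tau)$. Let $t_f:\cA_f(x)\to\cA_f(x+y)$ be the composite of the projections in (D2), and their inverses, along a path made of short horizontal and vertical steps.

\begin{thm}\label{thm:sod}
Let $\sigma$ be an autoequivalence of $\cC$, together with a permutation of $\Xi$, such that $(\sigma f)(x+y)=f(x)$ and $\sigma\cA_f(x)=\cA_{\sigma f}(x+y)$ for all $x$. Fix a point $x$ off the walls. Then there are a decomposition $(\cB_f)_{f\in\Xi}$ with $\sigma\cB_f=\cB_{\sigma f}$, and linear equivalences $m_f:\cA_f(x)\to\cB_f$ with
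$$m_{\sigma f}^{-1}\,\sigma\, m_f\simeq t_{\sigma f}^{-1}\,\sigma .$$
\end{thm}

\begin{proof}
Suppose that, in (D2), passing from $x$ to $x'$ reverses the order within certain blocks of consecutive indices and changes nothing else. By descending induction, the two decompositions are related as in (M1) on each block. For $h=\pi$ the whole order is reversed. So the final segments at $x$ are the initial segments at $x'$, and all our decompositions are admissible.

\emph{Step 1: complex parameters.} Put $\psi=\theta+\theta'$, $s=e^{-2i\theta}$ and $s'=e^{-2i\theta'}$. There are unique $a_f,b_f\in\CC$ with
$$f=e^{i\psi}(a_f+b_fs+\bar b_fs'+\bar a_fss').$$
The right side defines a function $z_f(s,s',\psi)$ on $\overline\DD\times\overline\DD\times\RR$, where $\DD$ is the open unit disc. Let $\Omega$ be the connected open subset on which the $z_f$ are distinct. We pull the covering of \S\ref{subsec:mut} back to $\Omega$.

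Call $\theta'$ \emph{generic} if its horizontal line is not a wall and the functions $f(\cdot,\theta')$ are distinct. This excludes finitely many values modulo $\pi$. For generic $\theta'$, the face $\Omega\cap\{s'=e^{-2i\theta'}\}$ contains all points with $|s|<1$, so it is contractible.

Let $\theta$ increase, and avoid each collision by a small half circle with $\operatorname{Im}\theta<0$. The differences $f-g$ have simple zeros, so each colliding cluster makes a counterclockwise half turn. By the first paragraph, the decompositions $\cA(\theta,\theta')$ therefore belong to one section over this face, and the transport is given by the projections in (D2). The same holds with the variables exchanged. Hence all given decompositions at points of $\Omega$ lie in one connected component $\Omega'$ of the covering.

\emph{Step 2: trivial monodromy.} We show that $\pi_1(\Omega)$ acts trivially on $\Omega'$ and on the components. We have
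$$|a+\bar bs'|^2-|b+\bar as'|^2=(|a|^2-|b|^2)(1-|s'|^2).$$
So the collision locus in $\DD\times\DD$ is a finite union of distinct graphs $s=\mu_j(s')$, with $\mu_j\in\Aut(\DD)$.

Projection to $s'$ is a fibre bundle on the complement of these graphs, away from finitely many values of $s'$. Over any compact subdisc it has a section with $s$ constant and close to $1$. Hence $\pi_1(\Omega)$ is generated by the fundamental group of any general fibre $\DD\setminus\{\mu_j(s')\}_j$.

Choose a generic $\theta_0'$ and put $s_0'=e^{-2i\theta_0'}$. We may assume that the points $\mu_j(s_0')=e^{-2i\theta_j}$ are distinct and that no $x_j=(\theta_j,\theta_0')$ lies on a wall. Take $s'\in\DD$ close to $s_0'$. The fundamental group of its fibre is generated by small loops near the images of the $x_j$, joined to the base point by paths which can be pushed into the face $s'=s_0'$.

By (D1), components whose functions agree at $x_j$ are mutually orthogonal. So the constant family $\cA(x_j)$ is a section near $x_j$, with trivial transport. By Step 1 it agrees with the section on the face. Thus every generator acts trivially. We obtain a section $\cA_f(\omega)$ over all of $\Omega$, with transport independent of the path.

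\emph{Step 3: the centre.} Take $s'=0$ and $|s|$ small and non-zero, so that $z_f=e^{i\psi}(a_f+b_fs)$. Choose $\psi$ so that distinct values of $e^{i\psi}a_f$ have distinct real parts. As $s$ goes round its circle, each cluster with a common value of $a_f$ makes a full turn. By Step 2 and (M2), the section is constant on this circle, with trivial transport. Let $(\cB_f)$ be its value, and let $m_f$ be the transport from $x$.

Translation by $y$ extends to the map $(s,s',\psi)\mapsto(\zeta^{-2}s,\zeta^2s',\psi)$ of $\Omega$, which carries $z_f$ to $z_{\sigma f}$. The functor $\sigma$ commutes with mutations. It preserves our section at real points, hence everywhere. The circle is stable under this map, so both assertions follow.
\end{proof}

\section{Disjointness of cohomology}\label{sec:disj}

In this section only, ordinary letters $G,L,U,\dots$ denote algebraic groups, and $G$ is any connected reductive group. For a Levi subgroup $L$, let $\mathcal S$ be the set of $x\in G$ such that $L\cap{}^xL$ contains a maximal torus of $G$.

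\begin{thm}\label{thm:mackey}
Let $(L,LU)$ be a $\zeta$-pair. The complex of bimodules $\RHom_{G^F}(C^G_U,C^G_U)$ is an iterated extension of complexes indexed by $x\in L^F\backslash\mathcal S^F/L^F$. The one indexed by $x$ represents the functor
$$\cR^L_{L\cap{}^xL}\circ{}^*\cR^{{}^xL}_{L\cap{}^xL}\circ\operatorname{ad}x,$$
formed with the $\zeta$-pairs whose unipotent radicals are $L\cap{}^xU$ and ${}^xL\cap U$.
\end{thm}

We shall express this complex as the trace of a functor, and compute the trace using Theorem \ref{thm:sod}.

\subsection{Intertwining kernels}
For a quotient stack $\mathcal X$ over $\overline\F_p$, let $D(\mathcal X)$ be the category of bounded constructible $\Qb$-complexes. Let $\hD(\mathcal X)$ be its category of pro-objects, formed in the usual enhancement \cite{LZ}, so that it is triangulated. Functors are extended termwise. We ignore Tate twists and write $\int$ for direct image with compact support.

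Let $L$ be a Levi subgroup of $G$, and let $\varphi$ be the identity or, if $L$ is $F$-stable, $F$. Let $G/_\varphi L$ be the quotient by $g\mapsto lg\varphi(l)^{-1}$. We omit $\varphi$ when it is the identity. Convolution $*$ makes $\hD(G/L)$ monoidal, with unit $\delta$, and this category acts on $\hD(G/_FL)$.

Fix a Borel subgroup $B=TU_B$ of $L$, with $B$ and $T$ stable under $\varphi$. For $n$ prime to $p$, put
$$B^{(n)}=\{(b_1,b_2,t)\in B\times B\times T\mid b_1\in t^nb_2U_B\}.$$
This group acts on $G$ by $g\mapsto b_1g\varphi(b_2)^{-1}$, and it contains $B$ diagonally. Let $\cJ_\varphi(G,L)$ be the thick subcategory generated by the direct images of $B^{(n)}$-equivariant complexes under $G/_\varphi B\to G/_\varphi L$. Let $\hJ_\varphi(G,L)$ be its category of pro-objects. The map just used is smooth and proper. By the projection formula, a convolution lies in $\hJ$ as soon as one factor does.

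Let $\eps_L$ be the image of $\delta$ under the left adjoint of $\hJ(L,L)\subseteq\hD(L/L)$. Like every object of $\hD(L/L)$, it commutes with $\hD(G/L)$. It is invariant under inversion, and under $F$ if $L$ is $F$-stable.

For a parabolic subgroup $LU$, put $e_U=(\Qb)_U[2\dim U]$. The inclusion of left $U$-equivariant complexes has left adjoint $e_U*-$ and a right adjoint $\Av_{U*}$.

\begin{lem}\label{lem:mon}
Let $LU$ and $LU'$ be parabolic subgroups of $G$.
\begin{enumerate}[\rm(i)]
\item $\eps_L*E\simeq E$ for all $E\in\hJ_\varphi(G,L)$.
\item The functor $e_{U'}*-$ is an equivalence from the $U$-equivariant to the $U'$-equivariant objects of $\hJ_\varphi(G,L)$, with inverse $\Av_{U*}$.
\item $e_U*\eps_G$ lies in $\hJ(G,L)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\nu$ be the fibre of $\delta\to\eps_L$, and let $E,E'\in\cJ_\varphi(G,L)$. The functor $\kappa\mapsto\kappa*E$ on $D(L/L)$ has a right adjoint $[E,-]$. This adjoint commutes with direct image from $B$ to $L$ and preserves $B^{(n)}$-equivariance. So $[E,E']\in\cJ(L,L)$, and $\Hom(\nu*E,E')=0$. Since $\nu*E\in\hJ_\varphi(G,L)$, it vanishes.

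(ii) The two functors are adjoint. They preserve $B^{(n)}$-equivariance and commute with direct image from $B$ to $L$. So it suffices to check the unit and counit on complexes which are left equivariant for the Borel subgroup $BU$ or $BU'$, up to a Kummer local system. This is the classical invertibility of intertwining functors; see \cite{BBM04}.

We recall the argument. One reduces to adjacent Borel subgroups. The two functors then have kernels $j_!\mathcal L$ and $j_*\mathcal L^{-1}[2]$, where $j$ is the inclusion of the complement of the diagonal in $\mathbb P^1\times\mathbb P^1$ and $\mathcal L$ is a twisted local system of rank one. Off the diagonal, the stalk of either composite is the cohomology of a tame local system on $\mathbb G_m$ with compact support at one end only, which is zero. On the diagonal it is $\RG_c(\mathbb A^1)[2]=\Qb$.

(iii) A generator of $\cJ(G,G)$ is an integral, over the flag variety of $G$, of conjugates of one equivariant complex. Stratify the flag variety by $LU$-orbits. Each orbit contains a Borel subgroup containing $B$, and the corresponding conjugate $E$ is $B^{(n)}$-equivariant. Up to shift, the orbit contributes the direct image from $B$ to $L$ of $\int_{u\in U}uEu^{-1}$. Convolution with $e_U$ turns this integral into a shift of $e_U*E*e_U$, which is $B^{(n)}$-equivariant.
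\end{proof}

Put $I_{U',U}=e_{U'}*e_U[-\dim U/(U\cap U')]$. By Lemma \ref{lem:mon} there is an object $I^{-1}_{U',U}$ of $\hJ(G,L)$ whose products with $I_{U',U}$ are $\eps_L*e_U$ and $\eps_L*e_{U'}$. If $U\cap U''\subseteq U'$, then $U'=(U'\cap U'')(U'\cap U)$, and so $I_{U'',U'}*I_{U',U}\simeq I_{U'',U}$.

Now let $L$ be $F$-stable. For $\kappa\in\hD(G/L)$, put $\DL(\kappa)=\int_{g\in G}\kappa(g^{-1}F(g))$. This carries an action of $G^F\times L^F$.

\begin{lem}\label{lem:DL}
We have $\DL(\eps_L*\kappa)\simeq\DL(\kappa)\simeq\DL(\eps_G*\kappa)$. Moreover $\DL(I_{U,FU})\simeq C^G_U$ and $\DL(I_{FU,U}^{-1})\simeq(C^G_U)^\vee$.
\end{lem}

\begin{proof}
View a representation $E$ of $L^F$ as a sheaf on $L/_FL\subseteq G/_FL$. Let $c:G/_FL\to G/_FG$ be the projection. Base change and Lang's theorem give $c_!(\kappa*E)\simeq\DL(\kappa)\otimes_{L^F}E$.

Every irreducible $E$ occurs in the cohomology of a Deligne--Lusztig variety $\{gU_B\mid g^{-1}F(g)\in U_B\dot wU_B\}$ of $L$ \cite[7.7]{DL76}. That cohomology is the direct image from $L/_FB$ of the local system on $B\dot wB$ defined by the covering $(t,x)\mapsto txF(t)^{-1}$, where $t\in T$ and $x\in U_B\dot wU_B$. This local system is $B^{(n)}$-equivariant for $n=|T^{wF}|$. Hence $E\in\cJ_F(L,L)$. The first assertion follows from Lemma \ref{lem:mon}(i), applied to $L$ and to $G$.

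Let $n=\dim\bY_U$. The variety
$$X=\{(g,u,u')\in G\times U\times FU\mid g^{-1}F(g)=uu'\}$$
is an iterated affine space bundle over $\bY_U$, of relative dimension $2\dim U-n$. This gives $\DL(I_{U,FU})\simeq C_U^G$.

By Lemma \ref{lem:mon}(ii) we have $I_{FU,U}^{-1}*E\simeq\Av_{U*}(e_{FU}*E)[n]$. This complex descends to $G/_FLU$, which is proper over $G/_FG$. So $c_!$ agrees on it with $c_*[-2\dim U]$. As $e_{FU}*E$ is a shifted local system on a closed subvariety, only ordinary direct images remain. We obtain $\DL(I_{FU,U}^{-1})\simeq\RG(X)[n]\simeq\RG(\bY_U)[n]$, and Poincar\'e duality finishes the proof.
\end{proof}

\subsection{Bruhat strata}
Choose an inner product on real cocharacters which is invariant under conjugation and under $\phi$. Let $a,a',b\in X_*(Z^\circ(L))\otimes\RR$ define parabolic subgroups $LU$, $LU'$ and $LV$. Then $G$ is the disjoint union of the strata $USV$, for $S\in L\backslash\mathcal S/L$. Put $f_S(a,b)=\langle a,{}^xb\rangle$, for any $x\in S$.

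\begin{lem}\label{lem:strata}
Let $S\ne S'$. If $US'V$ meets the closure of $USV$, or if $U'S'V$ meets $USV$, then $f_S(a,b)<f_{S'}(a,b)$. For $x\in S$ and $Q={}^x(LV)$ we have
$$\{u\in U'\mid ux\in USV\}=(U\cap U')(U'\cap Q).$$
\end{lem}

\begin{proof}
The form $\langle\cdot,b\rangle$ is a positive combination of highest weights which define projective embeddings of $G/LV$. We may assume that it is one such weight. The image of $S$ is a closed $L$-orbit. Its vectors have a single $Z^\circ(L)$-weight $\mu_S$, and $\mu_S(a)=f_S(a,b)$.

A vector over $USV$ is the sum of a non-zero vector over $S$ and of weight vectors whose weights are strictly larger on $a$. For a vector in the closure, the first summand is also allowed to vanish. In both situations we therefore find a vector of this form whose $\mu_{S'}$-component is non-zero and lies over $S'$. This gives the inequality.

If $u\in U'$ and $ux\in USV$, then comparing $\mu_S$-components shows that $u\in UQ$. Let $Q^-$ be the opposite of $Q$ with respect to ${}^xL$. Each of $U$ and $U'$ is the product of its intersection with the unipotent radical of $Q^-$ and its intersection with $Q$. The last assertion follows by comparing the two factorisations of $u$.
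\end{proof}

\subsection{Proof of Theorem \ref{thm:mackey}}
Let $L\times L$ act on $G$ by left and right multiplication, and diagonally on $G\times G$. The category $\cK=\hD((G\times G)/(L\times L))$ is monoidal under
$$(E\circ E')(g_1,g_3)=\int_{g_2}E(g_1,g_2)\otimes E'(g_2,g_3).$$
Our operators are the functors $-\circ E'$. Put $\Tr(E)=\int_gE(g,F(g))$, with its action of $L^F\times L^F$. Since $F$ is a universal homeomorphism,
\begin{equation}\label{eq:cyc}
\Tr(E\circ F_*E')\simeq\Tr(E'\circ E).
\end{equation}

\emph{Step 1: two kinds of kernels.} For $\kappa,\kappa'\in\hD(G/L)$, put
$$(\kappa\boxdot\kappa')(g_1,g_2)=\int_h\kappa(g_1h^{-1})\otimes\kappa'(h^{-1}g_2).$$
This is monoidal in $(\kappa,\kappa')$. In its trace, substitute $g=g_1^{-1}g_2$ and $h=F(g_1)^{-1}g_2$. This substitution is a $G^F$-torsor, so
\begin{equation}\label{eq:outer}
\Tr(\kappa\boxdot\kappa')\simeq\DL(\kappa)\otimes_{G^F}\DL(\kappa').
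\end{equation}

Next let $x\in S$, $L'={}^xL$ and $M=L\cap L'$. Identify $S$ with $(L\times L')/M$ by $(l,l')\mapsto ll'^{-1}x$. For $\kappa\in\hD(L/M)$ and $\kappa'\in\hD(L'/M)$, let $\kappa\boxdot_S\kappa'$ be the kernel supported on $S\times S$ with value
$$\int_{m\in M}\kappa(l_1^{-1}l_2m)\otimes\kappa'(l_1'^{-1}l_2'm).$$
This is also compatible with products. Composition on the left with $1_S=\delta\boxdot_S\delta$ restricts the first variable to $S$. If $S$ is $F$-stable, we choose $x\in S^F$. Then Lang's theorem for $M$ gives
\begin{equation}\label{eq:inner}
\Tr(\kappa\boxdot_S\kappa')\simeq\DL(\kappa)\otimes_{M^F}\DL(\kappa').
\end{equation}

\emph{Step 2: the family.} Let $v$ define our $\zeta$-pair, and put $a_\theta=\re(e^{i\theta}v)$. Let $U_\theta$ be the unipotent radical of $P(a_\theta)$, and let $V_{\theta'}=U_{-\theta'}$. The walls are the lines on which a root outside $L$ vanishes at $a_\theta$ or at $a_{-\theta'}$. Off the walls, put
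$$1_{\theta,\theta'}=(\eps_L*e_{U_\theta})\boxdot(\eps_L*e_{V_{\theta'}}),\qquad\cC_{\theta,\theta'}=1_{\theta,\theta'}\circ\cK .$$
For $0\le h\le\pi$, the kernels $I_{U_{\theta+h},U_\theta}\boxdot\delta$ and $\delta\boxdot I_{V_{\theta'+h},V_{\theta'}}$ define equivalences between these categories. They are transitive and commute with each other. We use them to identify every $\cC_{\theta,\theta'}$ with $\cC=\cC_{0,0}$.

Let $\cA_S(\theta,\theta')\subseteq\cC_{\theta,\theta'}$ consist of the kernels whose stalks vanish unless the first variable lies in $U_\theta SV_{\theta'}$. Let $\Xi$ be the set of functions $f_S(a_\theta,a_{-\theta'})$, and let $\cA_f$ be the sum of the $\cA_S$ with function $f$. By Lemma \ref{lem:strata}, this sum is orthogonal, and (D1) and the first part of (D2) hold. The lemma also shows that the projections in (D2) respect the summands $\cA_S$.

We now compute these projections. Write $U=U_\theta$, $V=V_{\theta'}$, and $b={}^xa_{-\theta'}$. Let $d_S$ be the number of roots of $U$ which are negative on $b$. By equivariant descent, $r_S(E)=1_S\circ E[-d_S]$ is a linear equivalence from $\cA_S(\theta,\theta')$ onto
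$$\big((\eps_L*e_{L\cap{}^xV})\boxdot_S(\eps_{L'}*e_{L'\cap U})\big)\circ\cK .$$

Let $U'=U_{\theta+h}$. Among the roots of $U'$ which are not roots of $U$, let $n_+$, $n_0$ and $n_-$ be the numbers of those which are positive, zero and negative on $b$. For $E\in\cA_S(\theta,\theta')$, the value of $(e_{U'}\boxdot\delta)\circ E$ at $ll'^{-1}x\in S$ is
$$\int_{u\in U'}E(lul'^{-1}x,\cdot)[2\dim U'].$$
By Lemma \ref{lem:strata}, the integrand is supported on $(U\cap U')(L'\cap U')(U'\cap{}^xV)$. This set has codimension $n_-$ in $U'$, and the integrand depends only on the middle factor. So the result is $(\delta\boxdot_Se_{L'\cap U'})\circ E[2n_-]$. The number $d_S$ increases by $n_--n_+$, and $\dim U/(U\cap U')=n_++n_0+n_-$. The shifts therefore cancel:
\begin{equation}\label{eq:transport}
r_S\big((I_{U',U}\boxdot\delta)\circ E\big)\simeq(\delta\boxdot_SI_{L'\cap U',L'\cap U})\circ r_S(E).
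\end{equation}
The right side defines an equivalence, by Lemma \ref{lem:mon} applied to $M\le L'$. The symmetric formula holds when $\theta'$ increases. This proves (D2).

\emph{Step 3: the trace.} We have $F_*\cC_{\theta,\theta'}=\cC_{\theta+\tau,\theta'-\tau}$. Under our identifications, $F_*$ becomes the autoequivalence
$$\sigma(E)=(I^{-1}_{FU,U}\boxdot I_{U,FU})\circ F_*E$$
of $\cC$, where again $U=U_0$. It satisfies the hypothesis of Theorem \ref{thm:sod}, with $\sigma f_S=f_{F(S)}$. We obtain a decomposition $(\cB_S)$ with $\sigma\cB_S=\cB_{F(S)}$, and linear equivalences $m_S:\cA_S(0,0)\to\cB_S$.

By \eqref{eq:outer} and Lemma \ref{lem:DL}, $\Tr(\sigma1_{0,0})\simeq\RHom_{G^F}(C^G_U,C^G_U)$. Let $p_S$ be the projection of $1_{0,0}$ to $\cB_S$. Our complex is then an iterated extension of the $\Tr(\sigma p_S)$. By linearity, the projection $\cC\to\cB_S$ is $p_S\circ-$. So \eqref{eq:cyc} gives
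$$\Tr(\sigma p_S)\simeq\Tr(\sigma p_S\circ F_*p_S)\simeq\Tr(p_S\circ\sigma p_S).$$
This is zero unless $F(S)=S$.

Let $F(S)=S$, and put $m=m_Sr_S^{-1}$. Let $p'$ be the kernel displayed in Step 2 which generates the source of $m$. Put $\mu=m(p')$ and $\mu'=m^{-1}(p_S)$. By linearity, $m$ and $m^{-1}$ are given on objects by $\mu\circ-$ and $\mu'\circ-$. In particular $p_S\simeq\mu\circ\mu'$. Hence
$$\Tr(\sigma p_S)\simeq\Tr(\sigma\mu\circ F_*\mu')\simeq\Tr(\mu'\circ\sigma\mu)\simeq\Tr(m^{-1}\sigma m\,p').$$
By Theorem \ref{thm:sod} and \eqref{eq:transport},
$$m^{-1}\sigma m\,p'\simeq(\eps_L*I_{U_1,FU_1})\boxdot_S(\eps_{L'}*I^{-1}_{FU_2,U_2}),$$
where $U_1=L\cap{}^xU$ and $U_2=L'\cap U$. Now \eqref{eq:inner} and Lemma \ref{lem:DL} give $\Tr(\sigma p_S)\simeq C^L_{U_1}\otimes_{M^F}(C^{L'}_{U_2})^\vee$. The pairs involved are $\zeta$-pairs, with vectors ${}^xv$ and $v$. \qed

\begin{cor}\label{cor:disj}
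Let $(L,LU)$ be a $\zeta$-pair. Let $e$ be a central idempotent of $\Qb L^F$, stable under $\N_{G^F}(L)$, all of whose characters are $\zeta$-cuspidal. Then the $G^F$-modules $H^i_c(\bY_U,\Qb)e$ are pairwise disjoint, and
$$\dim\End_{G^F}(H^*_c(\bY_U,\Qb)e)=\dim\Qb\N_{G^F}(L)e .$$
\end{cor}

\begin{proof}
Let $\mu$ be $\zeta$-cuspidal. We claim that the complex ${}^*\cR^L_M\mu$ is zero for every $\zeta$-pair with $M\neq L$. If not, choose $M$ minimal with $E={}^*\cR^L_M\mu\ne0$. By transitivity and Theorem \ref{thm:mackey}, ${}^*\cR^L_M\cR^L_ME$ is an iterated extension of conjugates of $E$. So it has cohomology only in degrees where $E$ has.

On the other hand, $\cR^L_ME$ has the summand $\mu\otimes\RHom(E,E)$. So ${}^*\cR^L_M\cR^L_ME$ has the summand $E\otimes\RHom(E,E)$. Hence $\RHom(E,E)$ is concentrated in degree zero. Its dimension is then the norm of ${}^*R^L_M\mu=0$, a contradiction.

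After multiplication by $e$, only the terms with $x\in\N_{G^F}(L)$ survive in Theorem \ref{thm:mackey}. Each of them is $\Qb L^Fxe$, placed in degree zero.
\end{proof}

\section{An action of the normaliser}\label{sec:action}

From now on $\bG$, $G$, $\ell$ and $d$ are as in the introduction, and $G\unlhd\Ga$. Let $\ell^a$ be the $\ell$-part of $q^d-1$. Let $\bL$ be a $d$-split Levi subgroup, and let $\bS$ be the Sylow $d$-torus of $Z^\circ(\bL)$. Put
$$L=\bL^F,\qquad Z=\bS^F_\ell,\qquad A=\Omega_1(Z),\qquad N=\N_\Ga(A).$$

\begin{hpo}\label{hypo}
We have $\bL=\C^\circ_\bG(A)$ and $\Ga=GN$. Moreover, $e$ is an $N$-stable central idempotent of $\ZZ_\ell L$ all of whose characters are $\zeta$-cuspidal.
\end{hpo}

We assume this throughout the section. Let $X^1\subseteq X_*(\bS)\otimes\ZZ_\ell$ be the eigenlattice on which $F\equiv1\pmod\ell$. Then $Z\cong X^1/\ell^aX^1$. The finite group $(N\cap G)/L$ acts faithfully on $X^1$. Since $\ell$ is odd, it acts faithfully on $A$ by Minkowski's lemma. Hence
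\begin{equation}\label{eq:mink}
\C_G(A)=L,\qquad\ell^a\text{ divides }|[Z,n]|\text{ for }n\in(N\cap G)\setminus L .
\end{equation}
Note also that a subgroup of $Z$ which does not contain $A$ has index divisible by $\ell^a$.

Consider the group generated by the bijective endomorphisms of $\bG$ which commute with $F$. It maps onto $\Aut(G)$ with kernel $\langle F\rangle$ \cite[\S2.5]{GLS98}. Pulling back gives a central extension $\tN$ of $N$ by $\langle F\rangle\cong\ZZ$. It acts on $\bG$ and stabilises $\bL$ and $\bS$.

An element $n\in\tN$ acts on cocharacters as $p^{\nu(n)}$ times an isometry, where $\nu:\tN\to\frac12\ZZ$ is a homomorphism. Since $q=p^{\nu(F)}$,
\begin{equation}\label{eq:nu}
v_\ell(\nu(F))\le a-1 .
\end{equation}
The groups $N\cap G$ and $\C_\Ga(G)$ lift canonically to $\ker\nu$.

\subsection{The braid group}
Let $V$ be the $\zeta$-eigenspace of $\phi$ in $X_*(\bS)\otimes\CC$. Let $V^\circ$ be the complement of the hyperplanes defined by the roots outside $\bL$. After division by $p^{\nu(n)}$, the group $\tN$ acts on $V^\circ$ through a finite linear group $W$. All of this is defined over $k_0=\QQ(\zeta,\sqrt p)$.

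Call $v\in V^\circ$ \emph{generic} if it defines a $\zeta$-pair, and write $\bY(v)$ for the corresponding variety. Fix a generic $k_0$-rational point $v_0$, with unipotent radical $\bU$, and put $\bY=\bY(v_0)$. Let
$$\Pi=\tN\times_W\pi_1([V^\circ/W],v_0).$$
This is an extension of $\tN$ by $\pi_1(V^\circ)$. It contains $L$ and $\C_\Ga(G)$, which act trivially on $V$. We write $n\mapsto\bar n$ for the map $\Pi\to N$. The following is a topological form of the construction in \cite{BM97,DM14}.

\begin{lem}\label{lem:braid}
The group $\Pi$ acts on $H^*_c(\bY,\QQ_\ell)$, compatibly with its action on $G\times L$ by conjugation. An element of $L$ acts by conjugation, and $\C_\Ga(G)$ acts trivially.

If $d>1$, the action comes from an action on the perfection of $\bY$. It preserves the closed subset $\bY_0=G\bU/\bU\cong G$, on which $n$ acts as conjugation by $\bar n$.
\end{lem}

\begin{proof}
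Call a sequence of parabolic subgroups with Levi subgroup $\bL$ \emph{aligned} if the sign of each root changes at most once along it. Write $g\bU\sim g'\bU'$ if $g^{-1}g'\in\bU\bU'$. Let $(\bP,\bP',\bP'')$ be aligned. Then $g\bU\sim g''\bU''$ if and only if $g\bU\sim g'\bU'\sim g''\bU''$ for some $g'\bU'$, and this coset is unique.

Suppose that $(\bP,\bP',F\bP)$ and $(\bP',F\bP,F\bP')$ are aligned. Inserting $g'\bU'$ between $g\bU$ and $F(g\bU)$ defines a $G\times L$-equivariant morphism $\bY_\bU\to\bY_{\bU'}$. It sends $g\bU$ to $g\bU'$ for $g\in G$. Its composite with the analogous map $\bY_{\bU'}\to\bY_{F\bU}$ is $F$, and the same holds one step further. So it is a universal homeomorphism.

Let $d>1$. For $v\in V^\circ$, put $\bP_-(v)=\bP(\re e^{-i\epsilon}v)$ with $\epsilon>0$ small. If $v'$ is generic and close to $v$, then $\bP=\bP_-(v)$ and $\bP'=\bP(\re v')$ satisfy the two conditions above. Indeed, they can differ only at roots with $\alpha(v)\in i\RR$, and such a root has opposite signs for $\bP$ and $F\bP$. Likewise $F\bP$ and $F\bP'$ can differ only where $\alpha(\zeta v)\in i\RR$. Such a root has the same sign for $\bP'$ and $F\bP$ if $\tau<\pi$, and opposite signs for $\bP'$ and $F\bP'$ if $\tau=\pi$.

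We have thus identified the perfections of all $\bY(v')$ with $v'$ near $v$. Let $w$ be near $v$, and let $v'$ be near $w$. Then both
$$(\bP_-(v),\bP_-(w),\bP',F\bP_-(v))\quad\text{and}\quad(\bP_-(w),\bP',F\bP_-(v),F\bP_-(w))$$
are aligned. By uniqueness of the inserted coset, the identifications near $v$ and near $w$ agree. They therefore define an $\tN$-equivariant local system on $V^\circ$, and so an action of $\Pi$. Finally, $G\cap\bU\subseteq\bigcap_iF^i(\bU)=1$, so $\bY_0\cong G$.

If $d=1$, then $H_c^*(\bY,\ZZ_\ell)=\ZZ_\ell Ge_U$, where $e_U$ is the averaging idempotent of $U=\bU^F$. Right multiplication by $e_{U'}$ is an isomorphism $\ZZ_\ell Ge_U\to\ZZ_\ell Ge_{U'}$ \cite{HL94}. These maps are transitive along aligned sequences, and we use them in the same way.
\end{proof}

Put $M_1=H^*_c(\bY,\QQ_\ell)e$, $M=\QQ_\ell\Ga\otimes_{\QQ_\ell G}M_1$ and $\cE=\End_{\QQ_\ell\Ga}(M)^{\mathrm{op}}$. The rule
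$$(\gamma\otimes c)\cdot n=\gamma\bar n\otimes n^{-1}(c)$$
defines a homomorphism $\rho:\Pi\to\cE^\times$ which extends the right action of $L$. The algebra $\cE$ is $\Ga/G$-graded, and $\rho(n)$ is a unit of degree $\bar nG$. So Corollary \ref{cor:disj} gives
\begin{equation}\label{eq:dim}
\dim\cE=\dim\QQ_\ell Ne .
\end{equation}

\subsection{Congruences}
Suppose that $d>1$. By \cite[\S3.A]{BDR17}, an $\ell$-subgroup of $G\times Z$ with a fixed point on $\bY$ is conjugate to a diagonal subgroup $\Delta Q$, with $Q\le Z$. Moreover $\bY^{\Delta A}$ is the Deligne--Lusztig variety of $\C_\bG(A)$ for the group $\C_\bU(A)=1$, so it lies in $\bY_0$.

Consequently Rickard's complex \cite{Ri94,Ro02} for $\bY\setminus\bY_0$ has the following property.
\begin{enumerate}
\item[$(*)$] As $G\times Z$-modules, its terms are projective relative to the subgroups $\Delta Q$ with $\ell^a\mid[Z:Q]$.
\end{enumerate}
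This complex is functorial in the homotopy category, and depends only on the \'etale site.

\begin{lem}\label{lem:occur}
Let $\chi\in\Irr(G)$, and let $j\in\cO L$ be an idempotent with $\ell\nmid\chi(j)$. Then $\chi$ occurs in $H^*_c(\bY,\Qb)j$.
\end{lem}

\begin{proof}
If $d=1$, the multiplicity is $\chi(e_Uj)\equiv\chi(j)\pmod\ell$, by \eqref{eq:idem}. Let $d>1$. The subset $\bY_0$ contributes $\chi(j)$ to the alternating sum of the multiplicities. A term $X$ of the complex for $\bY\setminus\bY_0$ contributes the rank of $\Hom_{\cO G}(Xj,V_\chi)$, where $V_\chi$ is a lattice affording $\chi$. By $(*)$, this $\cO Z$-lattice is projective relative to proper subgroups of $Z$. So its rank is divisible by $\ell$.
\end{proof}

For $\theta\in\Irr(Z)$, let $e_\theta$ be the corresponding idempotent. Define two $\cO$-algebras, inside the group algebras over $\Qb$:
$$\widetilde\Lambda=\sum_\theta\cO\Pi\, ee_\theta,\qquad\Lambda=\sum_\theta\cO N\,ee_\theta .$$
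The map $x\mapsto\bar x$ sends $\widetilde\Lambda$ onto $\Lambda$. Let $s_0(x)$ be $|Z|$ times the coefficient of $1$ in $x$. This is a symmetrising form on $\Lambda$. Indeed, before multiplication by $e$, the elements $ne_\theta$ and $e_\theta n^{-1}$ form dual bases, where $n$ runs over representatives of $N/Z$.

For a $\Ga$-endomorphism $f$ of the induced cohomology, let $t(f)$ be $|\Ga|^{-1}$ times its alternating trace. Put $s=|Z|t$ and $R=\rho(\widetilde\Lambda)$. For $c\in Z(\cO\Ga)$, let $c_M$ be its action on $M\otimes\cO$.

\begin{prop}\label{prop:order}
The algebra $R$ is a full $\cO$-order in $\cE\otimes\cO$. The rule $\bar x\mapsto\rho(x)$ defines an isomorphism $\Lambda/\ell^a\Lambda\to R/\ell^aR$. Modulo $\ell$, it identifies $s_0$ with $s$. For $c\in Z(\cO\Ga)$ we have $c_M\in R$, and modulo $\ell$ this element corresponds to $\br_Z(c)e$.
\end{prop}

\begin{proof}
We claim that, for all $x\in\widetilde\Lambda$,
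\begin{equation}\label{eq:cong}
s(\rho(x))\equiv s_0(\bar x)\pmod{\ell^a},\qquad s(c_M\rho(x))\equiv s_0(\br_Z(c)\bar x)\pmod\ell .
\end{equation}
Since $e\in\ZZ_\ell L$, we may work with the whole cohomology and take $x=ne_\theta$, with $n\in\Pi$. Then
$$s(c_M\rho(x))=\sum_{u\in Z}\theta(u^{-1})\,t(c_M\rho(nu)).$$
Each term lies in $\cO$, because $\RG_c(\bY,\cO)$ is perfect over $\cO G$. If $c=1$ and $\bar n\notin G$, both sides of \eqref{eq:cong} vanish by the grading. So for the first congruence we may assume that $\bar n\in G$.

Suppose that $\bar n$ does not centralise $Z$. The right sides of \eqref{eq:cong} vanish. Conjugating by $Z$ shows that $t(c_M\rho(nu))$ depends only on the coset $u[Z,\bar n]$. So the sum is divisible by $|[Z,\bar n]|$, and \eqref{eq:mink} applies.

Suppose that $\bar n$ centralises $Z$, and let $d>1$. Then $c_M\rho(nu)$ commutes with $\Ga\times Z$. By $(*)$, the contribution of $\bY\setminus\bY_0$ to its trace is divisible by $\ell^a|\Ga|$. The contribution of $\bY_0$ to $t$ is the coefficient of $1$ in $c\bar nu$, as required.

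If $d=1$, then $\rho(n)$ is right multiplication by an element of $e_U\cO\Ga e_U$, and $t$ is the coefficient of $1$. By \eqref{eq:mink}, $\br_Z$ is multiplicative modulo $\ell^a$ on $(\cO G)^Z$. It sends each $e_{U'}$ to $|U'|^{-1}\equiv1$. It therefore also sends to $1$ the elements which define the inverse intertwining maps. The element representing $\rho(n)$ is a product of such elements and of $\bar n$. This proves \eqref{eq:cong}.

Choose $x_1,\dots,x_r\in\widetilde\Lambda$ lifting a basis of $\Lambda$. By \eqref{eq:cong}, the matrix $(s(\rho(x_ix_j)))$ is invertible over $\cO$. So by \eqref{eq:dim} the $\rho(x_i)$ form a basis of $\cE\otimes\cO$ over the fraction field of $\cO$. Their $\cO$-span is self-dual for $s$. Every element of $R$, and also $c_M$, pairs integrally with this span, and so lies in it. The remaining assertions follow from \eqref{eq:cong} and self-duality.
\end{proof}

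\subsection{Interpolation of Galois twists}
The next lemma adapts the method of \cite{Lit18}. It is here that we use $\ell\neq2$ most seriously.

\begin{lem}\label{lem:interp}
Let $H$ be a group with a normal, topologically finitely generated pro-$\ell$ subgroup $P$. Let $\sigma$ be an automorphism of $H$ which stabilises $P$ and is trivial on $H/P$. Suppose that $\sigma$ acts on $P^{\mathrm{ab}}$ by a topological generator $\lambda$ of $\ZZ_\ell^\times$. Let $R$ be an $\cO$-order, and let $\rho:H\to R^\times$ be a homomorphism with $\rho(P)\subseteq1+\ell^aR$, where $a\geq1$.

Then there is a homomorphism $\rho_0:H/P\to R^\times$ with $\rho_0\equiv\rho\pmod{\ell^a}$. The element $\rho_0(g)$ lies in the $\QQ_\ell$-span of $\rho(Pg)$, and it equals $\rho(g)$ if $\sigma(g)=g$.
\end{lem}

\begin{proof}
Every homomorphism from $P$ to a profinite group is continuous. Let $I$ be the augmentation ideal of $\ZZ_\ell[[P]]$. For $g\in H$, the automorphism $\sigma$ acts on $I^ng/I^{n+1}g$ by $\lambda^n$. Put $Q_n(X)=\prod_{i=0}^{n-1}(X-\lambda^i)$. Then $Q_n(\sigma)g\in I^ng$, and so $\rho(Q_n(\sigma)g)\in\ell^{an}R$. On the other hand,
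$$v_\ell(Q_n(\lambda^n))=\sum_{i=1}^nv_\ell(\lambda^i-1)\le\frac{n\ell}{(\ell-1)^2}\le\frac{3n}4 .$$
Hence the series
$$f_g(X)=\sum_{n\ge0}\frac{Q_n(X)}{Q_n(\lambda^n)}\,\rho(Q_n(\sigma)g)$$
converges in the $\ell$-adic completion of $R[X]$. For $n\ge1$ the denominator has valuation at most $n-1$. So $f_g\equiv\rho(g)\pmod{\ell^a}$.

Newton's interpolation formula gives
$$X^m=\sum_{n=0}^m\frac{Q_n(\lambda^m)}{Q_n(\lambda^n)}Q_n(X).$$
It follows that $f_g(\lambda^m)=\rho(\sigma^mg)$ for all $m\ge0$. By Strassman's theorem, a non-zero series of this kind has only finitely many zeros in $\ZZ_\ell$. Therefore $f_{gh}=f_gf_h$ and $f_{\sigma g}(X)=f_g(\lambda X)$. Thus $\rho_0(g)=f_g(0)$ defines a $\sigma$-invariant homomorphism $H\to R^\times$, congruent to $\rho$ modulo $\ell^a$.

Let $x\in I$. Then $\prod_{i=1}^n(\sigma-\lambda^i)x\in I^{n+1}$, and so
$$\prod_{i=1}^n(1-\lambda^i)\cdot\rho_0(x)\in\ell^{n+1}R .$$
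Letting $n$ grow gives $\rho_0(x)=0$. Hence $\rho_0$ is trivial on $P$. The last assertion is clear from the series.
\end{proof}

\subsection{The bimodule}

\begin{thm}\label{thm:bimodule}
Assume Hypothesis \ref{hypo}. The right action of $L\C_\Ga(G)$ on $M$ extends to an action of $N$ which induces an isomorphism of $\Ga/G$-graded algebras
$$\QQ_\ell Ne\xrightarrow{\ \sim\ }\End_{\QQ_\ell\Ga}(M)^{\mathrm{op}}.$$
The functor $M\otimes_N-$ induces a Turull map from the irreducible characters of $\Qb Ne$ onto the irreducible constituents of the $\Ga$-module $M\otimes\Qb$. It commutes with restriction to $N\cap G$ and $G$, where the corresponding map is induced by $M_1$ and is also a Turull map.
\end{thm}

\begin{proof}
Let $P$ be the pro-$\ell$ completion of $\pi_1(V^\circ)$. Let $H$ be the extension of $\tN$ by $P$ obtained from $\Pi$. By Proposition \ref{prop:order}, $\rho$ maps $\pi_1(V^\circ)$ into $1+\ell^aR$. So it extends to $H$.

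The absolute Galois group of $k_0$ acts on the geometric \'etale fundamental group of $[V^\circ/W]$ at $v_0$, and trivially on its quotient $W$. Hence it acts on $H$. This action is trivial on the quotient $\tN$ and on the subgroup $L\C_\Ga(G)$.

Since $V^\circ$ is a complement of rational hyperplanes, $P^{\mathrm{ab}}$ is a sum of copies of $\ZZ_\ell(1)$. As $k_0$ is unramified at $\ell$, its $\ell$-adic cyclotomic character is surjective. So Lemma \ref{lem:interp} applies and gives $\rho_0:\tN\to R^\times$. Each $\rho_0(n)$ lies in $\cE$ and has degree $\bar nG$.

By Proposition \ref{prop:order} and Nakayama's lemma, $\rho_0(\tN)$ spans $\cE$. So $z=\rho_0(F)$ is central. It has trivial degree, and $z\in1+\ell^aR$ because $F$ maps to $1\in N$. By \eqref{eq:nu}, the formula
$$\rho_1(n)=\rho_0(n)\exp\Big(-\frac{\nu(n)}{\nu(F)}\log z\Big)$$
makes sense, and the second factor lies in $1+\ell R$. The homomorphism $\rho_1$ is trivial on $F$, so it factors through $N$. It agrees with $\rho$ on $L\C_\Ga(G)$.

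The induced map $\Lambda\to R$ is an isomorphism modulo $\ell$, hence an isomorphism. Thus $\QQ_\ell Ne\cong\cE$ as graded algebras. The simple components attached to corresponding characters $\psi$ and $\chi$ are then Morita equivalent over $\QQ_\ell$. This gives (T1).

Identify $\Lambda$ with $R$. By Corollary \ref{cor:disj}, each constituent $\chi$ occurs in a single cohomological degree. So
$$s=|Z|\sum_\psi\pm\frac{\chi(1)}{|\Ga|}\psi,\qquad s_0=|Z|\sum_\psi\frac{\psi(1)}{|N|}\psi .$$
The form $s_0$ is symmetrising and $s\equiv s_0\pmod\ell$. Hence $s=s_0(u\,\cdot)$ for some central $u\in1+\ell\Lambda$. Applying the central character $\omega_\psi$ to $u$ gives (T2).

For $c\in Z(\cO\Ga)$, Proposition \ref{prop:order} gives $\omega_\chi(c)\equiv\omega_\psi(\br_Z(c))\pmod\ell$. As $N=\N_\Ga(Z)$, this is (T3).

Finally, the grading gives $M\cong M_1\otimes_{\QQ_\ell(N\cap G)}\QQ_\ell N$. This proves the assertion on restriction. The arguments above apply equally to the components of trivial degree.
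\end{proof}

\section{Characters of height zero}\label{sec:proofs}

\subsection{Good primes}
In this subsection $\ell$ satisfies the assumptions of Theorem \ref{main2}. The centraliser in $\bG$ of an abelian $\ell$-subgroup of $G$ is then a Levi subgroup; see \cite[\S13.2]{CE04}.

\begin{lem}\label{lem:tori}
Let $\bL$ be an $F$-stable Levi subgroup, and let $A=\Omega_1(Z(\bL)^F_\ell)$.
\begin{enumerate}[\rm(i)]
\item $A$ lies in the Sylow $d$-torus of $Z^\circ(\bL)$.
\item If $x\in\N_G(\bL)$ has order $\ell$ and $[A,x]\ne1$, then $[A,x,x]\ne1$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\bG=\SL_n$ and $\ell\mid n$, we replace $\bG$ by $\GL_n$. This changes neither the rational $\ell$-elements nor the $d$-tori.

Let $\bT\le\bL$ be an $F$-stable maximal torus. The lattice $X_*(\bT)\otimes\ZZ_\ell$ is a summand of a permutation module for the Weyl group. For classical types this follows from the standard coordinates. For exceptional types, use the map $y\mapsto\sum_\alpha\alpha(y)\alpha^\vee$. It is multiplication by twice the Coxeter number, which is prime to $\ell$.

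It follows that the fixed points of any Weyl group element on $\bT[\ell^\infty]$ form a divisible group. The real fixed space of such an element is an intersection of root hyperplanes. Also, the quotient of the character lattice by the span of any set of roots has no $\ell$-torsion. So each of these fixed groups is the common kernel of a set of roots, and every such kernel in $\bT[\ell^\infty]$ is divisible.

The $\ell$-part $\phi_\ell$ of $\phi$ lies in the Weyl group. It fixes $A$, since $\phi$ acts on $A$ by the scalar $q^{-1}$. By divisibility, $A$ lies in the torus $\bT_1=(Z(\bL)^{\phi_\ell})^\circ$. On this torus $\phi$ has $\ell'$-order. This gives (i).

In (ii), $x$ acts on $Z(\bL)$ as an element of the Weyl group. So $\bT_1[\ell^\infty]^x$ is divisible, which means that $H^1(\langle x\rangle,X_*(\bT_1)\otimes\ZZ_\ell)=0$. The same vanishing holds for the direct summand $X^1$. Hence $X^1$ is a sum of trivial and regular $\ZZ_\ell\langle x\rangle$-lattices. So $A\cong X^1/\ell X^1$ has a Jordan block of size $\ell\ge3$.
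\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $A$ be a maximal normal elementary abelian subgroup of $D$. Since $\ell$ is odd, $\Omega_1(\C_D(A))=A$ \cite[III.12.1]{Hu67}. Put $\bL=\C_\bG(A)$. Let $b$ be a block with a maximal Brauer pair $(D,b_D)$, and let $(A,b_A)\le(D,b_D)$. The block $b_A$ of $L$ has defect group $\C_D(A)$. Hence $A=\Omega_1(Z(\bL)^F_\ell)$. By Lemma \ref{lem:tori}(i), $\bL$ is $d$-split, and $A$ is the group so denoted in Section \ref{sec:action}.

Let $A'$ be another normal elementary abelian subgroup of $D$. Then $[A,A',A']=1$. By Lemma \ref{lem:tori}(ii), $A'\le\C_D(A)$, and so $A'\le A$. Thus $A$ is unique, and $\N_\Ga(D)\le N$.

Let $e$ be the sum of the blocks of $L$ which are covered by blocks of $N\cap G$ with defect group $D$. It lies in $\ZZ_\ell L$, it is $N$-stable, and it contains $b_A$. The defect groups of its blocks contain no element of order $\ell$ outside $A$.

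We check that each character $\mu$ of $e$ is $\zeta$-cuspidal. Let $\bM\ne\bL$ belong to a $\zeta$-pair of $\bL$. The Sylow $d$-torus of $Z^\circ(\bM)$ is larger than $\bS$. So $Z(\bM)^F$ contains an element $z\notin A$ of order $\ell$.

Let $xy\in\bM^F$ have $\ell$-part $x$, and put $\bH=\C_\bL(x)$ and $\bM'=\C_\bM(x)$. The generalised decomposition maps commute with Lusztig restriction \cite[Thm.~21.4]{CE04}. Thus
$${}^*R^\bL_\bM\mu(xy)={}^*R^\bH_{\bM'}(d^x\mu)(y).$$
The characters in the Lusztig series of $\ell'$-elements form a basic set for $\bH^F$ \cite{Ge93}. So on $\ell$-regular elements, $d^x\mu$ is a linear combination of such characters $\eta$. By Brauer's second main theorem, their defect groups contain no conjugate of $z$, and hence $d^z\eta=0$. The central $\ell$-element $z$ lies in the kernel of every constituent of ${}^*R^\bH_{\bM'}\eta$. Therefore
$${}^*R^\bH_{\bM'}\eta(y)={}^*R^\bH_{\bM'}\eta(zy)={}^*R^{\C_\bH(z)}_{\bM'}(d^z\eta)(y)=0 .$$
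So $\mu$ is $\zeta$-cuspidal, and Hypothesis \ref{hypo} holds.

Let $\chi\in\Irr(b)$ have height zero, and let $i\in(\cO Gb)^D$ be a source idempotent belonging to $b_D$. We have $\chi(1)_\ell=[G:D]_\ell\,\chi(i)_\ell$; see \cite[\S6.11]{Lin18}. So $\ell\nmid\chi(i)$. Let $j\in\cO Lb_A$ be an idempotent lifting the Brauer image of $i$ at $A$. By \eqref{eq:idem} and Lemma \ref{lem:occur}, $\chi$ occurs in $M_1\otimes\Qb$.

Since $L=\C_G(A)$, each block of $L$ is covered by exactly one block of $N\cap G$. So all blocks of $\cO(N\cap G)e$ have defect group $D$. By (T2), (T3) and Brauer's first main theorem, the map of Theorem \ref{thm:bimodule} sends $\Irr_0(N\cap G\mid D)$ onto $\Irr_0(G\mid D)$. Its compatibility with restriction gives the statement for $\Ga$.
\end{proof}

\subsection{The inductive McKay--Navarro condition}
We now allow every odd prime $\ell\nmid q$ dividing $|G|$.

\begin{proof}[Proof of Theorem \ref{main1}]
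Let $\bS$ be a Sylow $d$-torus, and put $\bL=\C_\bG(\bS)$, $A=\Omega_1(\bS^F_\ell)$ and $e=1$. The group $\bL$ has no proper $d$-split Levi subgroup, so all its characters are $\zeta$-cuspidal.

We check that $\bL=\C_\bG^\circ(A)$. Suppose first that $\ell$ is as in Theorem \ref{main2}. By Lemma \ref{lem:tori}(i), $A$ lies in the central Sylow $d$-torus of $\C_\bG(A)$. That torus is contained in $\bS$, so it equals $\bS$ by comparison of ranks.

In the remaining cases $d\le2$, or else $\bG$ has type $\mathsf E_8$ with $\ell=5$ and $d=4$. These values of $d$ are regular, so $\bL$ is a maximal torus. For each root $\alpha$ we need some $y\in X^1$ with $\alpha(y)\in\ZZ_\ell^\times$.
\begin{itemize}
\item If $d\le2$, then $\zeta\phi$ fixes a regular vector, so it is a diagram automorphism for a suitable base. Let $y$ be the sum of the distinct coroots in the orbit of $\alpha^\vee$. Then $\alpha(y)\in\{1,2\}$.
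\item If $d=4$, then $\phi^2=-1$, and so $\alpha(\phi\alpha^\vee)=0$. For a suitable square root $c\in\ZZ_5$ of $-1$, the element $y=\alpha^\vee+c\phi\alpha^\vee$ lies in $X^1$. It has $\alpha(y)=2$.
\end{itemize}
Hence $N=\N_\Ga(A)$. Since Sylow $d$-tori are $G$-conjugate, $\Ga=GN$. So Hypothesis \ref{hypo} holds.

By Lemma \ref{lem:occur} with $j=1$, every character in $\Irr_{\ell'}(G)$ occurs in $M_1\otimes\Qb$. Applying (T2) to the trivial character shows that $[G:N\cap G]$ is prime to $\ell$. The first assertion now follows from Theorem \ref{thm:bimodule}.

Outside the listed exceptions, $N\cap G$ contains $\N_G(D)$ for some Sylow $\ell$-subgroup $D$ \cite[\S5]{Ma07}. Take $\Ga=G\rtimes\Aut(G)_D$. The Frattini argument gives $\N_\Ga(D)\le N$. So $N\cap G$ is a proper $\Aut(G)_D$-stable subgroup of $G$ containing $\N_G(D)$, and $\C_\Ga(G)\le N$.

Put $\mathcal G=\Gal(\Qb/\QQ_\ell)$. By \cite[Def.~1.5 and 3.1]{NSV20}, it suffices to show that our bijection $\psi\mapsto\chi$ is $N\times\mathcal G$-equivariant and has the following property. There are projective representations $\cP$ of $\Ga_\chi$ and $\cP'$ of $N_\psi$ over $\QQ^{\mathrm{ab}}$, associated with $\chi$ and $\psi$, such that:
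\begin{enumerate}[\rm(a)]
\item their factor sets consist of roots of unity and agree on $N_\psi$;
\item they give the same scalars on $\C_\Ga(G)$;
\item for $h\in(N\times\mathcal G)_\psi$, the functions on $\Ga_\chi/G\cong N_\psi/(N\cap G)$ defined by $\cP^h\sim\mu_h\cP$ and $\cP'^h\sim\mu'_h\cP'$ agree.
\end{enumerate}

Let $n\in N$ act on $M_1\subseteq M$ by $c\mapsto ncn^{-1}$. This makes $M_1$ a $\QQ_\ell[G\rtimes N]$-module, on which the subgroup $\C_\Ga(G)$ of $N$ acts trivially. Over $\Qb$ it is the direct sum of the spaces $V_\chi\otimes V_\psi^*$ for corresponding characters. This proves equivariance.

Choose $\cP'$ over $\QQ^{\mathrm{ab}}$ with a factor set of roots of unity. Each $n\in N_\psi$ acts on $V_\chi\otimes V^*_\psi$ as the tensor product of a unique operator $\cP(n)$ with the contragredient of $\cP'(n)$. Together with the action of $G$, this defines a projective representation $\cP$ of $\Ga_\chi=GN_\psi$ which satisfies (a) and (b). It comes from a representation of a finite central extension, so it can be written over $\QQ^{\mathrm{ab}}$.

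Finally, $M_1$ is defined over $\QQ_\ell$ and carries an action of all of $N$. So the representation $V_\chi\otimes V_\psi^*$ of $G\rtimes N_\psi$ is $h$-invariant, compatibly with the right action of $N\cap G$. By Schur's lemma, $\mu_h\mu_h'^{-1}=1$. This is (c).
\end{proof}

\end{document}
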